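\documentclass[11pt, reqno, a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1.2in]{geometry}

\newcommand{\vk}{\mathbf{k}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\epsilon}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\ol}{\overline}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\all}{\mathrm{all}}
\newcommand{\starsum}[1]{\sideset{}{{}^*}\sum_{#1}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
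\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Optimal weak approximation in four variables]{Optimal weak approximation for quadratic forms in four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-singular quadratic form in four variables. Lindqvist gave asymptotic formulae for the number of zeros of $F$ of size $P$ in a fixed residue class modulo $m$. We show that they hold with error $O(P/\phi(m))$, uniformly for $m\le P^{1/2}$. This range is optimal, and so is the error term at the end of the range. We deduce that a class which contains a primitive zero contains one of size $O(m^2)$, which is also optimal. If Dirichlet $L$-functions have no zeros with real part greater than $\Theta$, the error improves to $O(P^{\Theta+\eps}m^{1-2\Theta})$. For non-square determinant and classes which are not close to a small zero of $F$ we reach moduli $m\le P^{8/15-\eps}$, and $m\le P^{2/3-\eps}$ on average.
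\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a non-singular integral quadratic form in four variables with a non-trivial rational zero. Given $m\in\N$ and $\vk\in\Z^4$ with $F(\vk)\equiv0\md m$ and $(m,\vk)=1$, we study the integer solutions of
\begin{equation}\label{eq:problem}
F(\vx)=0,\qquad \vx\equiv\vk\md m,
\end{equation}
when $m$ is allowed to grow with the size of $\vx$. Fix a smooth weight $w:\R^4\to[0,\infty)$ whose support is compact and avoids the origin, and put
\[
N_{F,w}(P;m,\vk)=\sum_{\substack{\vx\equiv\vk\md m\\F(\vx)=0}}w(P^{-1}\vx).
\]
We write $N^\prim_{F,w}(P;m,\vk)$ for the same sum over primitive $\vx$. The case $m=1$ was treated by Heath-Brown \cite{hb}. For a fixed modulus the following is known.

\begin{thm}[Lindqvist \cite{lin}, Getz \cite{getz}]\label{thm:known}
There are constants $C_i=C_i(F,w,m,\vk)$, with $C_1=0$ unless $\det F$ is a square, such that
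\[
N_{F,w}(P;m,\vk)=C_1P^2\log P+C_2P^2+O_{F,w,m,\eps}(P^{1+\eps}).
\]
\end{thm}

Lindqvist \cite[Theorems 1.2 and 1.3]{lin} proved this with error $O(P^{3/2+\eps})$ for square determinant and $O(P^{5/3+\eps})$ otherwise, and the error stated above is due to Getz. Lindqvist also found that for non-square determinant $C_2$ can differ from the Hardy--Littlewood prediction. Huang, Schindler and Shute \cite{hss2} evaluated the difference and explained it by a Brauer--Manin obstruction; see also \cite{bk}.

Less is known when $m$ grows. For non-square determinant, \cite[Theorem 1.2]{hss2} counts the primitive zeros which are congruent to \emph{some} unit multiple of $\vk$. The relative error there is $O(m^4P^{-1+\eps})$, which allows $m\le P^{1/4-\eps}$, and the authors raise the question of the best error term. In five or more variables they reach $m\le P^{1/2-\eps}$, see \cite{hss1}. We obtain the full range in four variables, for a single residue class and with no $\eps$. Throughout, $C_1$ and $C_2$ are the constants of Theorem \ref{thm:known}. Typically they have size about $m^{-3}$.

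\begin{thm}\label{thm:main}
If $\det F$ is a square, then uniformly for $m\le P^{1/2}$ and all $\vk$,
\[
N_{F,w}(P;m,\vk)=C_1P^2\log P+C_2P^2+O_{F,w}(P/m).
\]
\end{thm}

\begin{thm}\label{thm:main2}
If $\det F$ is not a square, then uniformly for $m\le P^{1/2}$ and all $\vk$,
\[
N_{F,w}(P;m,\vk)=C_2P^2+O_{F,w}(P/\phi(m)).
\]
Moreover, either $N^\prim_{F,w}(P;m,\vk)=0$ for every $P>0$, or in the same range
\[
N^\prim_{F,w}(P;m,\vk)=C^\prim P^2\Big(1+O_{F,w}\Big(\frac{m^2}P\Big)\Big),\qquad
C^\prim\asymp_{F,w}\frac1{m^3}\prod_{p|m}\Big(1-\frac{\chi(p)}p\Big).
\]
Here $\chi$ is the quadratic character of $\Q(\sqrt{\det F})$, and $C^\prim$ does not depend on $P$.
\end{thm}

So the asymptotic formula for primitive solutions holds as soon as $P/m^2\to\infty$. Summing over the unit multiples of $\vk$ gives the relative error $O(m^2/P)$ in the problem of \cite{hss2}. For every $F$ there are classes, with $m$ arbitrarily large, whose smallest solution has size $\gg m^2$ (Example \ref{ex:1}). Thus the range is optimal, and so is the following consequence of the proofs.

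\begin{cor}\label{thm:cor}
Whatever the determinant of $F$, if \eqref{eq:problem} has a primitive solution then it has one with $|\vx|\ll_F m^2$.
\end{cor}

One may compare this with the bound $O(m^2\log m)$ of Kamber and Varj\'u \cite{kv} for lifting elements of $\mathrm{SL}_n(\Z/m\Z)$ to $\mathrm{SL}_n(\Z)$.

Example \ref{ex:1} also shows that the error terms above are attained when $P\asymp m^2$. For larger $P$ the error is governed by zeros of $L$-functions.

\begin{thm}\label{thm:zeros}
Let $1/2\le\Theta<1$, and suppose that no Dirichlet $L$-function has a zero with real part greater than $\Theta$. Then, whatever the determinant of $F$, we have uniformly for $m\le P^{1/2}$ and all $\vk$
\[
N_{F,w}(P;m,\vk)=C_1P^2\log P+C_2P^2+O_{F,w,\Theta,\eps}(P^{\Theta+\eps}m^{1-2\Theta}).
\]
\end{thm}

The preprint \cite{oai} gives $\Theta=7/8$, and with it the error $O(P^{7/8+\eps}m^{-3/4})$. The generalised Riemann hypothesis, of which a proof has been announced in \cite{alp}, gives $O(P^{1/2+\eps})$. This exponent is best possible already for $m=1$ (Example \ref{ex:2}). We have not checked these two works, so we keep the zero-free region as a hypothesis. Our other results do not use it.

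It is suggested in \cite{hss1} that moduli beyond $P^{1/2}$ might be admissible under a Diophantine condition on the class. Put
\[
H=H(m,\vk)=\min\{|\vc|:\ \vc\in\Z\vk+m\Z^4,\ \vc\ne\mathbf 0,\ F(\vc)=0\}.
\]
Then $1\le H\ll m$, and $H\ge m^{1-\eps}$ for almost all classes $\vk$.

\begin{thm}\label{thm:beyond}
Suppose that $\det F$ is not a square, and let $\mathcal E(\vk)$ denote either $N_{F,w}(P;m,\vk)-C_2P^2$ or the corresponding difference for primitive solutions. For $m\le P$ we have
\[
\mathcal E(\vk)\ll_{F,w,\eps}P^\eps\Big(\frac P{mH^{1/2}}+\frac{P^{1/2}}{H^{1/2}}+\frac{P^{2/3}}{m^{1/2}}\Big)
\]
and
\[
\frac1{\phi(m)}\starsum{r\md m}|\mathcal E(r\vk)|^2\ll_{F,w,\eps}P^\eps\Big(\frac{P^2}{m^2H}+1\Big).
\]
\end{thm}

If $H\ge m^{3/8}$, the first bound saves a power over $P^2m^{-3}$ for $m\le P^{8/15-\eps}$. If $H\ge m^{1-\eps}$, the second gives square-root cancellation up to $m=P^{2/3}$, where one expects only about one solution in each class. We are not able to treat individual classes for $P^{8/15}<m<P^{2/3}$.

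The papers \cite{hb,lin,getz,hss1,hss2} use the $\delta$-method. We use instead the classical description of the zeros of $F$ as Hermitian matrices $vv^*$ of rank one, which is an explicit form of the Eisenstein series approach of \cite{fmt}. Poisson summation and Weil's bound are then applied as for the divisor function in arithmetic progressions \cite{hoo}. The main difficulty lies in removing common factors from the coordinates of $v$. When $P\asymp m^2$, Weil's bound handles factors of norm below $m^{1/2-\eps}$, and a trivial count handles those of norm above $m^{1/2+\eps}$. We close the gap with a bound for congruent pairs of solutions. This bound was suggested by the multiplicative energy estimates of Konyagin \cite{kon}, see also \cite{kerr,as}, although our proof is different.

\subsection*{Notation}
From now on implied constants may depend on $F$, $w$, $\Theta$ and $\eps$, but never on $m$ or $\vk$. The value of $\eps$ may change from line to line. We write $e_q(t)=e^{2\pi it/q}$, and $|\cdot|$ is a fixed norm. The letter $r$ denotes a unit modulo $m$, a starred sum runs over units, and $d^{-1}r$ is taken modulo $m$. The letter $\psi$ denotes a Dirichlet character modulo $m$, and $\psi_0$ is the principal one. For a function $g$ on $(\Z/m\Z)^\times$ we put
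\[
\|g\|_2^2=\starsum r|g(r)|^2,\qquad \widehat g(\psi)=\frac1{\phi(m)}\starsum r g(r)\ol{\psi(r)}.
\]
A \emph{zero} of a form is always a non-zero vector. We set $\chi=1$ if $\det F$ is a square, and we put
\[
\rho=1*\chi,\qquad \nu=m\prod_{p|m}(1-\chi(p)/p),
\]
so that $m^{1-\eps}\ll\nu\ll m^{1+\eps}$. None of our upper bounds uses that $w\ge0$.

\subsection*{Outline}
Section \ref{sec:herm} sets up the parametrisation. In Section \ref{sec:S} we apply Poisson summation and bound the resulting exponential sums, and in Section \ref{sec:pairs} we count congruent pairs of solutions. The results above are proved in Section \ref{sec:proof}. Section \ref{sec:ex} contains the two examples.

\section{The Hermitian parametrisation}\label{sec:herm}
Let $K=\Q[t]/(t^2-\det F)$. This is either a quadratic field or $\Q\times\Q$, and we speak of the \emph{field case} and the \emph{split case}. Let $\OO$ be the maximal order and $\Delta$ its discriminant, and choose $\theta\in\OO$ with $\ol\theta=-\theta$ and $\theta^2=\Delta$. In the split case $\Delta=1$ and $\theta=(1,-1)$, and ideals are understood to be invertible. We give $K^2\otimes\R$ the Euclidean norm of $\mathbb C^2$ or of $\R^2\times\R^2$. In the latter case we write $v=(a,b)$.

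Let $V$ be the lattice of Hermitian $2\times2$ matrices over $\OO$, with the quadratic form $\det$ and the bilinear form $B(x,y)=\det(x+y)-\det x-\det y$. For column vectors $v,v'\in K^2$ let $v^*$ be the conjugate transpose and put $[v,v']=v_1v_2'-v_2v_1'$. Then
\begin{equation}\label{eq:ident}
B(vv^*,v'v'^*)=\Nm[v,v']=-\det(vv'^*+v'v^*).
\end{equation}
In the split case $V$ is the lattice of all integer $2\times 2$ matrices, and $vv^*=ab^T$.

Call a problem \eqref{eq:problem} \emph{standard} if the form is $\det$ on $V$, the modulus is divisible by $2\Delta$, and the class contains a zero.

\begin{lem}\label{lem:red}
There are $n_0\in\N$ and a finite set of weights, depending only on $F$ and $w$, with the following property. To each pair $(m,\vk)$ one can attach $O(1)$ standard problems $(w_i,m_i,k_i)$, with $w_i$ in this set, $mn_0|m_i|mn_0^2$ and $H(m_i,k_i)\gg H(m,\vk)$, such that for $(r,mn_0)=1$
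\begin{align*}
N^\prim_{F,w}(P;m,r\vk)&=\sum_iN^\prim_{\det,w_i}(P;m_i,rk_i),\\
N_{F,w}(P;m,r\vk)&=\sum_{e|n_0^\infty,\ (e,m)=1}\ \sum_iN_{\det,w_i}(P/e;m_i,rk_i).
\end{align*}
In the second formula $i$ runs over the problems attached to $(m,e^{-1}\vk)$.
\end{lem}
\begin{proof}
Over $\Q$ the form $F$ is the sum of a hyperbolic plane and a multiple of the norm form of $K$. After scaling we may therefore identify $\Z^4$ with a sublattice $\Lambda\subset V$, and $F$ with a multiple of $\det$. Choose a multiple $n_0$ of $2\Delta$ with $n_0V\subset\Lambda$.

The elements of $\vk+m\Lambda$ which are not divisible in $\Lambda$ by a prime factor of $n_0$ form $O(1)$ classes $k'+mn_0^2V$. Let $g$ be the greatest common divisor of $mn_0^2$ and $k'$ in $V$. Since $n_0k'\in g\Lambda$, and no prime factor of $mn_0$ divides $k'$ in $\Lambda$, we have $g|n_0$. Put $k_i=k'/g$, $m_i=mn_0^2/g$ and $w_i(x)=w(gx)$, and discard the classes which contain no zero.

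A vector $x\equiv rk_i\md{m_i}$ is primitive in $V$ if and only if $gx$ is primitive in $\Lambda$, since only primes not dividing $mn_0$ matter in either case. This gives the first formula. For the second we first divide a solution by the part $e$ of its content which is composed of primes dividing $n_0$. Finally $g(\Z k_i+m_iV)\subset\Z\vk+m\Lambda$, which gives the claim about $H$.
\end{proof}

Until we return to Lemma \ref{lem:red} in Section \ref{sec:proof}, we consider only standard problems. Let $\fa$ run over fixed integral ideals representing the ideal classes, with $\fa=\OO$ in the split case. Then $f_\fa(u)=\Nm u/\Nm\fa$ is a primitive binary quadratic form of discriminant $\Delta$ on $\fa$. We write $\gcd x$ for the content of $x\in V$.

\begin{lem}\label{lem:param}
Let $x\in V$ be a zero of $\det$. The triples $(\fa,\eta,v)$ with $\eta=\pm1$, $v\in\fa\oplus\fa$ and $x=\eta vv^*/\Nm\fa$ form exactly $\rho(\gcd x)$ orbits under the action $(\eta,v)\mapsto(\eta\Nm u,uv)$ of the units $u\in\OO^\times$.
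\end{lem}
\begin{proof}
We have $x=tvv^*$ with $t\in\Q^\times$, and $v$ is unique up to multiplication by $K^\times$. Let $\fc(v)$ be the fractional ideal generated by the coordinates of $v$. The entries of $vv^*$ generate $\fc(v)\ol{\fc(v)}$, so
\begin{equation}\label{eq:content}
\gcd x=|t|\Nm\fc(v).
\end{equation}
A triple as in the lemma thus gives an integral ideal $\mathfrak n=\fc(v)\fa^{-1}$ of norm $\gcd x$. Conversely, given such an $\mathfrak n$, we can scale $v$, uniquely up to units, so that $\fc(v)\mathfrak n^{-1}$ is one of the ideals $\fa$. Then $t=\pm1/\Nm\fa$. The number of ideals $\mathfrak n$ is $\rho(\gcd x)$.
\end{proof}

Our class contains a zero, which we can write as $tv_0v_0^*$ with $\fc(v_0)$ integral and coprime to $m$. By \eqref{eq:content}, $t$ is a unit modulo $m$. We treat all the classes $rk$ together, so we may assume that $k=v_0v_0^*$.

\begin{lem}\label{lem:cong}
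Let $n|m$ and $v\in\fa\oplus\fa$. Then $vv^*/\Nm\fa\equiv rk\md n$ if and only if $v\equiv uv_0\md{n\fa}$ for some $u\in\fa/n\fa$ with $f_\fa(u)\equiv r\md n$. This $u$ is unique.
\end{lem}
\begin{proof}
After applying a matrix over $\OO$ which is invertible modulo $m$ we may assume that $v_0\equiv(1,0)^T$. The congruence then says that $f_\fa(v_1)\equiv r$, $f_\fa(v_2)\equiv0$ and $v_2\ol{v_1}/\Nm\fa\in n\OO$. Multiplying the last relation by $v_1$ gives $f_\fa(v_1)v_2\in n\fa$, so $v_2\in n\fa$. The converse is clear.
\end{proof}

For $n|m$ put
\[
L_n=\OO v_0+n\OO^2=\{v\in\OO^2:[v,v_0]\in n\OO\}.
\]
This lattice has index $n^2$ in $\OO^2$, and $[v,v']\in n\OO$ for $v,v'\in L_n$. Let $q|m$. In the field case let $\xi_q$ be a shortest non-zero vector of $L_{m/q}$. In the split case $L_{m/q}$ is a product of two sublattices of $\Z^2$ of index $m/q$, and we let $\xi_q=(a_q,b_q)$ consist of a shortest non-zero vector from each. Define
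\[
\ell_q=K\xi_q,\qquad J_q=|\xi_q\xi_q^*|,\qquad \ell=\ell_1,\qquad J=J_1.
\]

\begin{lem}\label{lem:latt}
Let $m=nq$ and $Z>0$.
\begin{enumerate}[(i)]
\item In the field case, the number of non-zero $v\in L_n$ with $|v|\le Z$ is $O(Z^2/J_q)$ on $\ell_q$ and $O(Z^4/n^2)$ off $\ell_q$. In the split case, the number of non-zero $a$ in the first factor of $L_n$ with $|a|\le Z$ is $O(Z/|a_q|)$ on $\Q a_q$ and $O(Z^2/n)$ off it, and similarly for the second factor.
\item We have $1\ll J_q\ll n$, $H\le qJ_q$, $J\ll q^2J_q$ and $J\ll H^2$.
\end{enumerate}
\end{lem}
\begin{proof}
In the field case every $v$ has a unit multiple of length $\asymp|vv^*|^{1/2}$, so $J_q\asymp|\xi_q|^2$. In the split case $J_q\asymp|a_q||b_q|$. In both cases, $J_q\ll|vv^*|$ for all $v\in L_n$ with $vv^*\ne0$.

In the field case let $\xi'$ be a shortest vector of $L_n$ off $\ell_q$. Since $\xi_q,\theta\xi_q,\xi',\theta\xi'$ are linearly independent over $\Q$, the successive minima of $L_n$ are $\asymp|\xi_q|,|\xi_q|,|\xi'|,|\xi'|$. Now (i) and $J_q\ll n$ follow from Minkowski's second theorem, as they do in the split case.

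The next two bounds hold because $q\xi_q\xi_q^*\in\Z k+mV$ and $q\xi_q\in L_m$. Finally, let $c\in\Z k+mV$ be a zero with $|c|=H$, and take $q=(\gcd c,m)$. The primitive part of $c$ is congruent to a unit multiple of $k$ modulo $m/q$. Lemmas \ref{lem:param} and \ref{lem:cong} give $J_q\ll H/q$, and so $J\ll qH\ll H^2$.
\end{proof}

Call a zero $x$ \emph{exceptional} if $B(\xi_1\xi_1^*,x)=0$. In the field case the exceptional zeros are the rational multiples of $\xi_1\xi_1^*$. In the split case they are the matrices $ab^T$ with $a\in\Q a_1$ or $b\in\Q b_1$. By \eqref{eq:ident} and Lemma \ref{lem:cong}, a non-exceptional zero $x\equiv rk$ has $|B(\xi_1\xi_1^*,x)|\gg m^2$, and hence
\begin{equation}\label{eq:gap}
|x|\gg m^2/J\gg m.
\end{equation}
Define
\[
R^\all(X;r)=\sum_{\substack{x\equiv rk\md m\\\det x=0}}\rho(\gcd x)w(x/X),
\]
and let $R(X;r)$ be the same sum over non-exceptional $x$. By M\"obius inversion, the non-exceptional zeros contribute
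\begin{equation}\label{eq:mob}
N'(P)=\sum_{d=1}^\infty\alpha(d)R(P/d;d^{-1}r)
\end{equation}
to $N_{\det,w}(P;m,rk)$, where $\alpha=\mu\chi\psi_0$. Their contribution to $N^\prim_{\det,w}(P;m,rk)$ is given by the same formula with $\alpha=(\mu*\mu\chi)\psi_0$.

\section{The sum $S(z;r)$}\label{sec:S}
The pairing $\langle z,u\rangle=\Tr(zu/\theta)/\Nm\fa$ identifies $\ol\fa$ with the dual of $\fa$. For $z\in\ol\fa$ and $q|m$ put
\begin{gather*}
S(z;r)=\sum_{\substack{u\in\fa/m\fa\\f_\fa(u)\equiv r\md m}}e_m(\langle z,u\rangle),\\
\GG_q(t,z)=\sum_{u\in\fa/q\fa}e_q(tf_\fa(u)+\langle z,u\rangle),\qquad
S_q(z;r)=\starsum{t\md q}e_q(-tr)\GG_q(t,z).
\end{gather*}
Detecting the congruence with additive characters gives
\begin{equation}\label{eq:levels}
S(z;r)=m\sum_{q|m,\ qz\in m\ol\fa}q^{-2}S_q(qz/m;r).
\end{equation}
Let $o(z)$ be the additive order of $z$ in $\OO/m\OO$.

\begin{lem}\label{lem:weil}
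We have $S_q(z;r)\ll q^{3/2+\eps}$ and $S(z;r)\ll\nu\,o(z)^{-1/2+\eps}$.
\end{lem}
\begin{proof}
Both sums factor over prime powers, up to multiplying $z$ by units. Let $q=p^j$. If $p\nmid2\Delta$, completing the square shows that $S_q$ is $\pm q$ times a Kloosterman sum, one of whose arguments is the unit $-r$. The Weil--Estermann bound \cite[Corollary 11.12]{ik} gives $|S_q|\le(j+1)q^{3/2}$.

If $p|2\Delta$ we may assume that $j\ge2$. In dual bases of $\fa$ and $\ol\fa$, let $Q$ be the Hessian matrix of $f_\fa$ and $Q'$ its adjugate, so that $Q'Q=-\Delta$. Shifting $(t,u)$ by multiples of $p^{\lceil j/2\rceil}$ shows that we need only sum over the pairs with
\[
f_\fa(u)\equiv r,\qquad tQu+z\equiv0\md{p^{\lfloor j/2\rfloor}}.
\]
These satisfy $\Delta tu\equiv Q'z$ and $\Delta^2t^2r\equiv f_\fa(Q'z)$. Modulo $p^{\lfloor j/2\rfloor}$ this leaves $O(1)$ values of the unit $t$, and then $O(1)$ values of $u$. So $S_q\ll q^{3/2}$, and the first bound follows.

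Now let $p^h\|m$, and let $p^i$ exactly divide the order of $z$ in $\ol\fa/m\ol\fa$. This order is a multiple of $o(z)$. By \eqref{eq:levels}, the factor of $S(z;r)$ at $p$ is $O(p^h(i+1)p^{-i/2})$. If $i=0$ and $p\nmid2\Delta$ it equals $p^h(1-\chi(p)/p)$. Multiplying over $p$ gives the second bound.
\end{proof}

Let $\mathcal Q$ be the set of $q|m$ for which $\ell_q\cap\OO^2$ contains a vector $\xi$ with $o([\xi,v_0])=q$. Put
\[
G(X)=\sum_{q\in\mathcal Q}\frac{W(XJ_q/m^2)}{q^{2/5}J_q},\qquad W(y)=\frac{\log(2+1/y)}{(1+y)^2}.
\]

\begin{prop}\label{prop:poisson}
We have $R(X;r)=\MM(X;r)+E(X;r)$, where
\[
\MM(X;r)=X^2(c_1\log X+c_2)+X(c_3\log X+c_4),
\]
the coefficients $c_i$ depend on $r$ only through $\chi(r)$, and for $X\gg1$
\begin{equation}\label{eq:Ebound}
E(X;r)\ll m^{1/2+\eps}+\nu m^{-2}XG(X).
\end{equation}
In the split case $c_1=I\nu m^{-4}$. In the field case $c_1=c_3=0$, $c_4\ll\nu m^{-2}$ and
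\begin{equation}\label{eq:c2}
c_2=\nu m^{-4}\sum_{\eta=\pm1}I_\eta(1+\chi(\eta r)).
\end{equation}
Here $I$ and $I_\eta$ depend only on $K$ and $w$. For $w\ge0$ they are non-negative, $I>0$ if $w$ is positive at some real zero, and in the field case $c_2=0$ implies that $R^\all(X;r)=0$ for all $X$.
\end{prop}

\subsection*{The field case}
Choose a smooth $\gamma\ge0$ with $\sum_{u\in\OO^\times}\gamma(uv)=1$ whenever $vv^*\ne0$. We take $\gamma$ constant if $K$ is imaginary, and a compactly supported function of $\log(|a|/|b|)$ if $K$ is real. Then $\Phi(v)=\gamma(v)w(\eta vv^*/\Nm\fa)$ is smooth and compactly supported. Lemmas \ref{lem:param} and \ref{lem:cong}, with Poisson summation in each class $uv_0$ modulo $m\fa$, give
\begin{equation}\label{eq:poisson}
R^\all(X;r)=\frac{X^2}{m^4}\sum_{\fa,\eta}\ \sum_{\xi\in\ol\fa\oplus\ol\fa}\widehat\Phi\Big(\frac{X^{1/2}\xi}m\Big)S([\xi,v_0];\eta r).
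\end{equation}
The Fourier transform is taken with respect to $\Tr([\xi,v]/\theta)/\Nm\fa$ and the measure which gives $\fa\oplus\fa$ covolume $1$.

The terms $\xi=0$ define $c_2X^2$. By a change of variables $\widehat\Phi(0)$ is independent of $\fa$, and also of $\eta$ if $K$ is real. The norm map $(\OO/m\OO)^\times\to(\Z/m\Z)^\times$ has image of index $2^{\omega(\Delta)}$, where $\omega$ counts distinct prime factors. So $S(0;\eta r)$ equals $2^{\omega(\Delta)}\nu$ if $\eta f_\fa$ represents $r$ modulo $m$, and is $0$ otherwise. There are $2^{\omega(\Delta)-1}$ genera of forms of discriminant $\Delta$ (positive definite if $\Delta<0$), and they contain equally many classes. Exactly one genus represents $r$ modulo $m$ if $\chi(r)=1$, and none does otherwise. This proves \eqref{eq:c2}. If $w\ge0$ and $c_2=0$, then for each $(\fa,\eta)$ either $\Phi=0$ or $S(0;\eta r)=0$, so $R^\all(X;r)=0$.

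Group the terms $\xi\ne0$ according to $q=o([\xi,v_0])$, so that $\xi\in L_{m/q}$, and use Lemmas \ref{lem:latt} and \ref{lem:weil}. The terms off $\ell_q$ contribute $O(\nu q^{-1/2+\eps}(q/m)^2)$. Terms on $\ell_q$ occur only for $q\in\mathcal Q$, and they contribute
\[
\ll\nu q^{-1/2+\eps}\frac X{m^2J_q}\Big(1+\frac{XJ_q}{m^2}\Big)^{-2}.
\]
Both are acceptable in \eqref{eq:Ebound}.

It remains to subtract the exceptional zeros, which come from $v\in\Omega=\ell\cap(\fa\oplus\fa)$. We may assume that $\Omega$ contains some $v\equiv uv_0$ with $(f_\fa(u),m)=1$. Then $u$ generates $\fa/m\fa$, so reduction modulo $m\fa$ identifies $\Omega/m\Omega$ with $(\fa/m\fa)v_0$. Apply Poisson summation in the plane $\Omega\otimes\R$. The zero frequencies give a term $-c_4X$ with $c_4\ll\nu m^{-2}$. The other frequencies carry sums $S(z;\eta r)$, and those of order $q$ modulo $m$ lie in $(m/q)\Omega^*$. Since $\theta\Omega\subset\Omega$, the two successive minima of $\Omega$ are comparable, and so are those of $\Omega^*$. The frequencies of order $q$ therefore contribute $O(\nu q^{-1/2+\eps}(q/m)^2)$, which is again acceptable.

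We describe the exceptional part in a second way. If it is not identically zero, it equals $\sum_{j\equiv r_0r}\rho(|j|)w(jx_0/X)$ for a unit $r_0$ and a primitive zero $x_0$. By Mellin inversion,
\[
R^\all(X;r)-R(X;r)=\frac1{\phi(m)}\sum_\psi\frac{\ol{\psi(r_0r)}}{2\pi i}\int_{(2)}L(s,\psi)L(s,\chi\psi)\,\widetilde w_\psi(s)\Big(\frac X{|x_0|}\Big)^sds,
\]
where $\widetilde w_\psi$ is entire and decays rapidly in vertical strips, uniformly in $\psi$ and $x_0$. Only $\psi_0$ and $\chi\psi_0$ give poles, so $c_4$ depends on $r$ only through $\chi(r)$. This completes the field case.

For later use we move the last contour to $\Re s=1/2$ and apply the fourth moment bound $\sum_\psi\int_{-T}^T|L(\frac12+it,\psi)|^4dt\ll(mT)^{1+\eps}$, valid for $T\ge2$ \cite[Theorem 10.1]{mon}. This gives
\begin{equation}\label{eq:line}
\|R^\all(X;\cdot)-R(X;\cdot)+c_4X\|_2^2\ll m^\eps X.
\end{equation}

\subsection*{The split case}
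Write $v_0=(a_0,b_0)$. By Lemmas \ref{lem:param} and \ref{lem:cong} and inclusion--exclusion, $R(X;r)$ is a signed sum of at most four expressions
\[
R_{\Omega,\Omega'}=\frac12\sum_{uu'\equiv r}\ \sum_{\substack{a\in\Omega\\a\equiv ua_0}}\ \sum_{\substack{b\in\Omega'\\b\equiv u'b_0}}w(ab^T/X).
\]
Here $\Omega$ is $\Z^2$ or $\Z^2\cap\Q a_1$, the latter being omitted unless it meets the class of $a_0$, and $\Omega'$ is defined similarly. Let $i$ and $j$ be their ranks. Choose a non-negative $\gamma\in C_c^\infty(0,\infty)$ with $\int\gamma(t)\,dt/t=1/2$, and put $\Phi(a,b)=\gamma(|a|)w(ab^T)$. Let $\delta_u$ be counting measure on $\{a\in\Omega:a\equiv ua_0\}$, and let $\lambda$ be the Lebesgue measure on $\Omega\otimes\R$ which gives $m\Omega$ covolume $1$. Define $\delta'_{u'}$ and $\lambda'$ likewise. With $A'=X/A$ we have
\begin{equation}\label{eq:split}
R_{\Omega,\Omega'}=\int_0^\infty\sum_{uu'\equiv r}\int\Phi\Big(\frac aA,\frac b{A'}\Big)\,d(\delta_u\otimes\delta'_{u'})\,\frac{dA}A.
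\end{equation}
We decompose
\[
\delta_u\otimes\delta'_{u'}=\big(\delta_u\otimes\lambda'+\lambda\otimes\delta'_{u'}-\lambda\otimes\lambda'\big)+(\delta_u-\lambda)\otimes(\delta'_{u'}-\lambda').
\]

The first bracket contributes $A'^jU(A)+A^iU'(A')-cA^iA'^j$ to the integrand, where $U$, $U'$ and $c$ do not depend on $r$. The function $U_0(A)=U(A)-cA^i1_{A\ge1}$ vanishes near $0$, and by Poisson summation it decays rapidly at infinity. The same holds for $U_0'(A')=U'(A')-cA'^j1_{A'\ge1}$. So the bracket contributes
\[
X^j\int_0^\infty U_0(A)\frac{dA}{A^{j+1}}+X^i\int_0^\infty U_0'(A')\frac{dA'}{A'^{\,i+1}}+c\int_1^XA^i(X/A)^j\frac{dA}A
\]
to \eqref{eq:split}. These terms make up $\MM$. A term $X^2\log X$ occurs only for $i=j=2$, and its coefficient is $c=\nu m^{-4}\int\Phi$.

To the remaining product we apply Poisson summation in $a$ and $b$. We obtain a sum over pairs of non-zero frequencies in $\Omega^*$ and $\Omega'^*$, in which the sum over $u,u'$ is some $S(z;r)$. Group the terms by $q=o(z)$. The first frequency then lies in $(m/q)\Omega^*$ if $i=1$, and in the first factor of $L_{m/q}$ if $i=2$. By Lemma \ref{lem:latt} and the bound $\det\Omega\ll m^{1/2}$, the sum over these frequencies $\zeta\ne0$ satisfies
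\[
\frac{(A/m)^i}{\det\Omega}\sum_\zeta\Big(1+\frac{A|\zeta|}m\Big)^{-20}\ll\frac qm\Big(1+\frac A{m^2}\Big)^{-5}+\frac A{m|a_q|}\Big(1+\frac{A|a_q|}m\Big)^{-6}.
\]
The last term comes only from $i=2$ and $\zeta\in\Q a_q$, and it is $O((1+A/m^2)^{-5})$. Multiply by the analogous bound for $\Omega'$ and integrate against $dA/A$. The three products containing a factor $q/m$ give $O((q/m)\log m)$. The fourth comes from frequencies on $\ell_q$, so it is present only for $q\in\mathcal Q$, and it gives $O(Xm^{-2}J_q^{-1}W(XJ_q/m^2))$. Lemma \ref{lem:weil} now yields \eqref{eq:Ebound}, and Proposition \ref{prop:poisson} is proved.\qed

\section{Congruent pairs of solutions}\label{sec:pairs}
For $n|m$ define
\[
\Lambda_n=\{y\in V+\Z k/n:\ B(k,y)\in n\Z\},\qquad \Gamma=\{y\in V:\ B(k,y)\in m\Z\}.
\]
The form $\det$ is integral on $\Lambda_n$, because $\det k=0$. By \eqref{eq:ident} we have $vv^*/n\in\Lambda_n$ for $v\in L_n$. The same identity shows that $B(k,\cdot)$ takes the value $1$ modulo $m$ on $V$, so $\Gamma$ has index $m$ in $V$.

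We claim that for $s\gg1$
\begin{equation}\label{eq:Gamma}
\#\{y\in\Gamma:|y|\le s\}\ll s^2+s^3/H+s^4/m.
\end{equation}
The dual $\Gamma^*$ with respect to $B$ satisfies $\Delta m\Gamma^*\subset\Z k+mV$. Every element of $\Z k+mV$ has determinant divisible by $m$, so the non-zero ones have size $\gg\min(H,m^{1/2})$. By transference, the last successive minimum of $\Gamma$ is $O(m/H+m^{1/2})$. All four minima are $\gg1$ and their product is $\asymp m$. Since $s^3m^{-1/2}\le s^2+s^4/m$, the claim follows.

\begin{lem}\label{lem:pairs}
Let $m=nq$ and $Y\gg1$. Let $\Gamma\subset\Gamma'\subset\Lambda_n$, with $\Lambda_n/\Gamma'$ cyclic of order dividing $m$. The number of pairs $v,v'\in L_n$ with
\[
|v|^2,|v'|^2\le nY,\qquad (vv^*-v'v'^*)/n\in\Gamma',\qquad \Nm[v,v']\ne0
\]
is $O\big((mY)^\eps[\Gamma':\Gamma](Y^2+Y^3/H+Y^4/m)\big)$. In the split case this remains true, uniformly in $t>0$, if the norm of $v=(a,b)$ is replaced by $|(a/t,tb)|$. In the field case it remains true if the last condition is replaced by $v,v'\notin\ell_q$.
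\end{lem}
\begin{proof}
For $u_1,u_2\in L_n$ put $\omega(u_1,u_2)=\theta(u_2u_1^*-u_1u_2^*)/n$. This is the polarisation of $vv^*/n$ at $(u_1,\theta u_2)$, so it lies in $\Lambda_n$. It is alternating and $\Z$-bilinear, and by \eqref{eq:ident}
\begin{equation}\label{eq:plucker}
\det\omega(u_1,u_2)=\Delta\Nm\big([u_1,u_2]/n\big).
\end{equation}
After extending scalars to $\mathbb C$, the six coordinates of $\omega(u_1,u_2)$ and $[u_1,u_2]$ are non-zero multiples of the six Pl\"ucker coordinates of $(u_1,u_2)$. If $u_1,u_2$ are independent over $\Q$, these two quantities therefore determine the plane $\Q u_1+\Q u_2$.

Given a pair $v,v'$, take $u_1=v+v'$ and $u_2=\theta(v-v')$. Then
\[
\omega(u_1,u_2)=2\Delta(vv^*-v'v'^*)/n\in\Gamma',\qquad [u_1,u_2]=-2\theta[v,v'].
\]
Let $e_1,e_2$ be a reduced basis of $L_n\cap(\Q u_1+\Q u_2)$, and let $j\ne0$ be the determinant of $(u_1,u_2)$ in this basis. Put $y=\omega(e_1,e_2)\in\Lambda_n$. Then $jy\in\Gamma'$, and $\det y$ is a non-zero integer by \eqref{eq:plucker}. Hence $1\ll|y|\ll Y/|j|$. We also have $|e_1|,|e_2|\ll(nY)^{1/2}$.

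Fix $y$ and $j$. The element $[e_1,e_2]/n\in\OO$ has the given non-zero norm $\det y/\Delta$, and in the field case it has size $O(Y)$. So it takes $O(Y^\eps)$ values, and there are $O(Y^\eps)$ possible planes. In each plane we must count integer matrices of determinant $j$ whose two rows have sizes $O((nY)^{1/2}/|e_1|)$ and $O((nY)^{1/2}/|e_2|)$. The product along one of the two diagonals is non-zero. Fixing the other diagonal and using the divisor bound, we find
\[
\ll\Big(\frac{nY}{|e_1||e_2|}\Big)^{1+\eps}\ll Y^\eps\frac Y{|y|}
\]
matrices, since $n|y|\ll|e_1||e_2|$.

For a given $j$, the vectors $y$ lie in at most $(j,m)[\Gamma':\Gamma]$ cosets of $\Gamma$. By \eqref{eq:Gamma}, those with $|y|\asymp s$ contribute
\[
\ll Y^\eps[\Gamma':\Gamma]\frac Ys\Big(s^2+\frac{s^3}H+\frac{s^4}m\Big)\sum_{0<|j|\ll Y/s}(j,m)\ll(mY)^\eps[\Gamma':\Gamma]Y^2\Big(1+\frac sH+\frac{s^2}m\Big).
\]
Summing over dyadic $s$ with $1\ll s\ll Y$ proves the bound. In the split case the map $(a,b)\mapsto(a/t,tb)$ preserves $\omega$, so the argument applies to the rescaled norm without change.

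For the last assertion we count pairs on a common $K$-line other than $\ell_q$. By Lemma \ref{lem:latt} there are $O(Z^4/n^2)$ such lines whose shortest vector in $L_n$ has length $\asymp Z$, and $n\ll Z^2\ll nY$. Each carries $O((nY/Z^2)^2)$ pairs. The total is $O(Y^{2+\eps})$.
\end{proof}

From now on we write $Y=X/m$. Let $R^+(X;r)$ be the sum of $\rho(\gcd x)$ over the non-exceptional zeros $x\equiv rk\md m$ with $|x|\le X$.

\begin{lem}\label{lem:small}
For $X\ll m^2$ we have
\[
\starsum rR^+(X;r)\ll m^\eps Y^2,\qquad \|R^+(X;\cdot)\|_2^2\ll m^\eps(Y^2+Y^3/H+Y^4/m).
\]
\end{lem}
\begin{proof}
By \eqref{eq:gap} we may assume that $Y\gg1$. We use Lemmas \ref{lem:param} and \ref{lem:cong}. In the field case we are counting vectors $v\in L_m\setminus\ell$, and after multiplying by a unit we have $|v|^2\ll X$. In the split case we are counting $(a,b)\in L_m$ with $a\notin\Q a_1$ and $b\notin\Q b_1$, and these lie in $O(\log m)$ regions $|(a/t,tb)|^2\ll X$. The first bound now follows from Lemma \ref{lem:latt}.

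For the second, by Cauchy's inequality it suffices to count pairs $v,v'$ in one region with $vv^*\equiv v'v'^*\md m$. Lemma \ref{lem:pairs} applies with $n=m$ and $\Gamma'=\Gamma$, since $\Lambda_m=\Gamma+\Z k/m$. This leaves only the split case with $\Nm[v,v']=0$. Say that $a$ and $a'$ are multiples of the same primitive vector $a''$. As $a$ is coprime to $m$, the vector $a''$ lies in the first factor of $L_m$, so $|a''|\gg m^{1/2}$. Write $vv^*=a''z^T$ and $v'v'^*=a''z'^T$. Then $z'\equiv z\md m$ and $|z'|\ll Xm^{-1/2}$. So each $v$ has $O(m^\eps(1+Y^2/m))$ partners $v'$, which is acceptable.
\end{proof}

For $X\ge m^{3/2}$ we apply Lemma \ref{lem:pairs} to the dual sum instead.

\begin{lem}\label{lem:large}
In the field case we have for $X\ge m^{3/2}$
\[
R^\all(X;r)=c_2X^2+\sum_{q|m}E_q(X;r)+E^\circ(X;r).
\]
Here $E_q$ depends on $r$ only modulo $q$, and
\begin{gather*}
E_q(X;r)\ll m^\eps q^{-1/2}\min(Y/J_q,m),\qquad E^\circ(X;r)\ll m^{1/2+\eps},\\
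\starsum r\sup_{X\le X'\le2X}|E^\circ(X';r)|^2\ll m^\eps\big(\min(Y,m)^2+X/H\big).
\end{gather*}
\end{lem}
\begin{proof}
Insert \eqref{eq:levels} into the terms $\xi\ne0$ of \eqref{eq:poisson}. For each $\fa$, $\eta$ and each factorisation $m=nq$ we obtain
\begin{equation}\label{eq:dual}
\frac{X^2}{m^3q^2}\sum_\xi\widehat\Phi\Big(\frac{X^{1/2}\xi}m\Big)S_q(z_\xi;\eta r),\qquad z_\xi=[\xi,v_0]/n\in\ol\fa,
\end{equation}
where $\xi$ runs over a subset of $L_n\setminus\{0\}$. Let $E_q$ collect the terms on $\ell_q$, and let $E^\circ$ collect all the others. The two pointwise bounds follow from Lemmas \ref{lem:latt} and \ref{lem:weil}.

For the mean square, we restrict $z_\xi$ to one of the $|\Delta|$ classes $z_0+\theta\ol\fa$. If $z=z_0+\theta\ol y$ with $y\in\fa$, the shift $u\mapsto u-t^{-1}y$ gives
\[
\GG_q(t,z)=\GG_q(t,z_0)\,e_q\Big(t^{-1}\frac{\Nm z-\Nm z_0}{\Delta\Nm\fa}\Big),
\]
where $t^{-1}$ is the inverse modulo $q$. Squaring out shows that $\GG_q(t,z_0)\ll q$.

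Consider the terms of \eqref{eq:dual} off $\ell_q$ with $|\xi|^2\le m/Y$. Extend the sum over $r$ to all residues and use orthogonality, and then do the same with $t$. The sum over $r$ of the squared modulus is $O(Y^4\mathcal N/(mq))$, where $\mathcal N$ counts pairs of such $\xi$ with $\Nm z_\xi\equiv\Nm z_{\xi'}\md q$. Since $B(k,\xi\xi^*/n)=n\Nm z_\xi$, this congruence says that $(\xi\xi^*-\xi'\xi'^*)/n$ lies in
\[
\Gamma'=\{y\in\Lambda_n:B(k,y)\in m\Z\}=\Gamma+\Z k/n.
\]
We have $[\Gamma':\Gamma]\le n$, and $\Lambda_n/\Gamma'$ embeds in $\Z/m\Z$. Apply Lemma \ref{lem:pairs} with $q/Y\le m^{1/2}$ in place of $Y$. It gives
\[
\frac{Y^4\mathcal N}{mq}\ll m^\eps\frac{Y^4n}{mq}\cdot\frac{q^2}{Y^2}\Big(1+\frac q{YH}\Big)\le m^\eps\Big(Y^2+\frac XH\Big).
\]
By the decay of $\widehat\Phi$, the terms with $|\xi|^2\asymp2^jm/Y$ satisfy the same bound with an extra factor $2^{-10j}$. For any $j\ge0$ there are no such terms unless $2^j\gg Y/m$. This proves the mean square bound for a fixed $X'$. The derivative $X\partial_XE^\circ$ has the same shape as $E^\circ$, with other Schwartz functions in place of $\widehat\Phi$. Sobolev's inequality therefore gives the bound for the supremum.
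\end{proof}

\section{Proof of main results}\label{sec:proof}
Let $\alpha$ be one of the two functions in \eqref{eq:mob}. For $x\ge1$ put
\[
\kappa(x)=\begin{cases}\prod_{p|m,\ \chi(p)=1}(1+1/p)&\text{if }\alpha=\mu\chi\psi_0,\\
1&\text{if }\alpha=(\mu*\mu\chi)\psi_0\text{ in the field case},\\
\log^3(3x)&\text{if }\alpha=(\mu*\mu)\psi_0\text{ in the split case}.\end{cases}
\]
Note that $\kappa(xy)\ll y^\eps\kappa(x)$ for $x,y\ge1$. The convolution device in the next proof is well known, see \cite{tao}.

\begin{lem}\label{lem:mob}
For $x\ge1$ the sums
\[
\frac1x\sum_{d\le x}|\alpha(d)|,\qquad\sum_{d\le x}\frac{\alpha(d)}d,\qquad\sum_{d\le x}\frac{\alpha(d)\chi(d)}d
\]
are $O(\kappa(x))$, and in the split case so is $\sum_{d\le x}\alpha(d)d^{-1}\log(x/d)$. Moreover
\[
\sum_{d\le x,\ d\equiv r\md m}|\alpha(d)|\ll m^\eps\kappa(x)(1+x/m).
\]
\end{lem}
\begin{proof}
We use Shiu's theorem \cite{shiu} in the following form. If $g\ge0$ is multiplicative and bounded by the divisor function, $(r,n)=1$ and $x\ge2n^2$, then
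\[
\sum_{d\le x,\ d\equiv r\md n}g(d)\ll\frac x{\phi(n)\log x}\exp\Big(\sum_{p\le x}\frac{g(p)}p\Big).
\]
Since $|\mu\chi|\le1$ and $|\mu*\mu\chi|\le\rho$, this and the divisor bound give the two estimates for $|\alpha|$. The remaining claims are trivial for $\alpha=(\mu*\mu)\psi_0$.

For any $\beta$ with $|\beta|\le1$ we have $x\sum_{d\le x}\beta(d)/d=\sum_{n\le x}(1*\beta)(n)+O(x)$. If $\beta=\mu\psi_0$ then $0\le1*\beta\le1$, so the right side is $O(x)$. If $\beta=\mu\chi\psi_0$ in the field case, then $(1*\beta)(n)=\prod_{p|n}(1-\chi\psi_0(p))$. As $\sum_p\chi(p)/p$ converges, Shiu's theorem bounds the right side by $O(x\kappa(x))$. For the logarithmic sum, write $\mu\psi_0$ as the convolution of $\mu$ with the indicator function of $\{e|m^\infty\}$, and use the classical bound $\sum_{d\le y}\mu(d)d^{-1}\log(y/d)\ll1$.

Finally let $\alpha=(\mu*\mu\chi)\psi_0$ in the field case. Then $\alpha\chi=\alpha$ and $0\le\rho*\alpha\le\rho$. From $\sum_{n\le y}\rho(n)=L(1,\chi)y+O(y^{1/2})$ we get
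\[
L(1,\chi)\,x\sum_{d\le x}\frac{\alpha(d)}d=\sum_{n\le x}(\rho*\alpha)(n)+O(x)\ll x.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:main}
For all $P>0$ the sum \eqref{eq:mob} satisfies
\[
N'(P)=P^2\sum_{d=1}^\infty\frac{\alpha(d)}{d^2}\Big(c_1\log\frac Pd+c_2(d^{-1}r)\Big)+O\Big(\kappa\Big(1+\frac P{m^2}\Big)\Big(\frac{\nu P}{m^2}+\frac{P^{1/2}}{m^{1/100}}\Big)\Big).
\]
\end{prop}
\begin{proof}
We shall choose a parameter $X_0$ with $1\ll X_0\ll m^2$. Put $D_0=P/X_0$ and $G_0=\sum_{j\ge-1}G(2^jX_0)$, and let
\[
U=m^{1/2+\eps}+\frac{\nu X_0G_0}{m^2}+\sup_{X\le X_0}\frac1{\phi(m)}\starsum r|R(X;r)|.
\]
Average Proposition \ref{prop:poisson} over the $r$ with a given value of $\chi(r)$. This shows that $\MM(tX_0;r)\ll U$ for $1/2\le t\le1$. The functions $t^2\log t$, $t^2$, $t\log t$ and $t$ are linearly independent on this interval. Hence
\[
\MM(tX_0;r)=t^2(b_1\log t+b_2)+t(b_3\log t+b_4),\qquad b_i\ll U.
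\]
Each $b_i$ is a linear combination of $1$ and $\chi(r)$, and $b_3=0$ in the field case.

Insert Proposition \ref{prop:poisson} into the terms $d\le D_0$ of \eqref{eq:mob}, with $t=D_0/d$. Extending the sum of the quadratic part of $\MM$ to all $d$ gives the stated main term. By Lemma \ref{lem:mob} the error in doing so is $O(UD_0\kappa(1+D_0))$. The same lemma gives the same bound for the sum of the linear part of $\MM$, and, with \eqref{eq:Ebound}, for the sum of $E$. So the total error is
\begin{equation}\label{eq:total}
\ll\kappa\Big(1+\frac P{m^2}\Big)\Big(\frac{m^2}{X_0}\Big)^\eps\frac{UP}{X_0}+\sum_{d>D_0}|\alpha(d)R(P/d;d^{-1}r)|.
\end{equation}

\emph{Suppose first that $J\le m^{1/4}$.} By \eqref{eq:gap} we can choose $X_0\asymp m^2/J$ so that $R(X;r)=0$ for $X\le X_0$. The last sum in \eqref{eq:total} and the last term of $U$ then vanish. As $J\ll q^2J_q$,
\[
G_0\ll\sum_{q\in\mathcal Q}\frac{\log^2(2+J/J_q)}{q^{2/5}J_q}\ll\sum_{q\in\mathcal Q}(qJ_q)^{-1/3}.
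\]
If $\ell_q\ne\ell$, then $[\xi_1,\xi_q]$ is a non-zero element of $(m/q)\OO$. This gives $JJ_q\gg m/q$, so these $q$ contribute $O(m^{-1/4+\eps})$.

To treat the other $q$, let $\Omega=\ell\cap\OO^2$, and let $q_0$ be the least positive integer with $q_0\Omega\subset L_m$. If $q\in\mathcal Q$ and $\ell_q=\ell$, then $q|q_0$. The index $g=[\Omega:\OO\xi_q]=\Nm\fc(\xi_q)$ is $O(J_q)$ by \eqref{eq:content}, and $gq\Omega\subset L_m$. So $qJ_q\gg q_0$. We also have $qJ_q\gg J^{1/2}$. These $q$ therefore contribute $\ll\sum_{q|q_0}q_0^{-1/6}J^{-1/12}\ll J^{-1/12}$. Thus $G_0\ll J^{-1/12}$, and
\[
\Big(\frac{m^2}{X_0}\Big)^\eps\frac U{X_0}\ll m^{-5/4+\eps}+\frac\nu{m^2}J^{-1/12+\eps}\ll\frac\nu{m^2},
\]
as required.

\emph{Now suppose that $J>m^{1/4}$.} Then $qJ_q\ge H\gg m^{1/8}$ by Lemma \ref{lem:latt}. Take $X_0=m^{3/2+1/20}$. We have $G_0\ll m^\eps H^{-2/5}\ll m^{-1/20+\eps}$, and the last term of $U$ is $O(m^{1/10+\eps})$ by Lemma \ref{lem:small}. So $U/X_0\ll m^{-21/20+\eps}$, which is acceptable.

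By \eqref{eq:gap}, the last sum in \eqref{eq:total} has $O(\log m)$ dyadic ranges $d\asymp D$, in which $Y=P/(mD)\ll m^{11/20}$. If $D\ge m$, we use the last bound of Lemma \ref{lem:mob} and the first bound of Lemma \ref{lem:small}. The range contributes
\[
\ll m^\eps\kappa(1+P/m^2)\frac DmY^2\ll\kappa(1+P/m^2)Pm^{-29/20+\eps}.
\]
If $D<m$, each class $d^{-1}r$ occurs $O(1)$ times. By Cauchy's inequality and the second bound of Lemma \ref{lem:small}, the range contributes
\[
\ll m^\eps\Big(\frac Pm\Big)^{1/2}\Big(Y+\frac{Y^2}H+\frac{Y^3}m\Big)^{1/2}\ll P^{1/2}m^{-1/80+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:main2}]
Consider first a standard problem. The exceptional solutions lie on a line, or on two planes meeting in a line. On each line or plane they form a single coset of a lattice, if there are any. By Poisson summation a plane contributes $cP^2+O(\min(1,P))$ to $N_{\det,w}$, and a line contributes $c'P+O(\min(1,P))$ with $c'\ll1/m$. Proposition \ref{prop:main} with $\alpha=\mu\chi\psi_0$ therefore gives, for all $P>0$,
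\begin{equation}\label{eq:standard}
N_{\det,w}(P;m,rk)=C_1P^2\log P+C_2P^2+O\Big(\frac Pm\prod_{\substack{p|m\\\chi(p)=-1}}\Big(1+\frac1p\Big)+P^{1/2}\Big).
\end{equation}
This error can be summed over $e$ in Lemma \ref{lem:red}, so \eqref{eq:standard} holds for every $F$, $m$ and $\vk$. Letting $P\to\infty$ identifies the constants with those of Theorem \ref{thm:known}. Since $P^{1/2}\le P/m$ for $m\le P^{1/2}$, we obtain both formulae for $N_{F,w}$.

In the field case there are at most two primitive exceptional zeros. For a standard problem and $P\gg m^2$, Proposition \ref{prop:main} with $\alpha=(\mu*\mu\chi)\psi_0=\alpha\chi$ gives
\[
N^\prim_{\det,w}(P;m,rk)=\frac{c_2(r)P^2}{L(2,\psi_0)L(2,\chi\psi_0)}+O\Big(\frac{\nu P}{m^2}\Big).
\]
By Proposition \ref{prop:poisson}, either $c_2(r)\asymp\nu m^{-4}$, or $c_2(r)=0$ and the left side vanishes for all $P$. The rest of Theorem \ref{thm:main2} now follows from Lemma \ref{lem:red}.
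\end{proof}

\begin{proof}[Proof of Corollary \ref{thm:cor}]
Take $w$ positive on the unit sphere. If $\det F$ is not a square, apply Theorem \ref{thm:main2} with $P=Tm^2$ for a large constant $T$. If $\det F$ is a square, the proof of Lemma \ref{lem:red} reduces us to a standard problem. For $T\ge1$, Proposition \ref{prop:main} with $\alpha=(\mu*\mu)\psi_0$ gives
\[
N'(Tm^2)=\nu T^2(c\log T+c')+O(\nu T\log^3(3T)),
\]
where $c\asymp1$ and $c'$ do not depend on $T$. Since $N'(m^2)\ge0$, we have $c'\ge-O(1)$. So $N'(Tm^2)>0$ for a sufficiently large constant $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
It suffices to treat standard problems with $T=P/m^2\ge1$. Indeed, by \eqref{eq:standard} the terms of Lemma \ref{lem:red} with $P/e<m_i^2$ have total error $O(P^{1/2+\eps})$, and $P^{1/2}\le mT^\Theta=P^\Theta m^{1-2\Theta}$.

We first show that for each $X>0$ one can write $E(X;r)=E^\flat(r)+E^\sharp(r)$ with
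\begin{equation}\label{eq:flat}
\sum_\psi|\widehat{E^\flat}(\psi)|\ll m^\eps\min(Y,m)\log(2+1/X),\qquad\|E^\sharp\|_2^2\ll m^\eps\min(Y^3,X).
\end{equation}
In the field case with $X<m^{3/2}$, take $E^\flat=-\MM$ and $E^\sharp=R$, and use Lemma \ref{lem:small} and \eqref{eq:gap}. In the field case with $X\ge m^{3/2}$, take $E^\flat=\sum_qE_q$. Since $E_q$ depends only on $r$ modulo $q$, we have $\sum_\psi|\widehat{E_q}(\psi)|\le q^{1/2}\max_r|E_q|$. So \eqref{eq:flat} follows from Lemma \ref{lem:large} and \eqref{eq:line}.

In the split case we take $E^\sharp=0$. Let $\beta_u$ be the measure $\delta_u-\lambda$ for $\Omega=\Z^2$, minus the same measure for $\Omega=\Z^2\cap\Q a_1$ if this lattice occurs. Define $\beta'_{u'}$ similarly. Then $E$ is given by \eqref{eq:split} with $\beta_u\otimes\beta'_{u'}$ in place of $\delta_u\otimes\delta'_{u'}$. A Fourier expansion writes $\Phi$ as a rapidly convergent series of products $\varphi(a)\varphi'(b)$ of smooth functions with fixed compact support, so it is enough to treat one product. Put $g_A(u)=\int\varphi(a/A)\,d\beta_u$.

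If $A\le m$, each class contains $O(1)$ vectors $a$ of size $O(A)$, and by Lemma \ref{lem:latt} there are $O(A^2/m)$ of them off $\Q a_1$ in total. The two Lebesgue measures contribute $O(A/m)$ to $g_A(u)$. If $A>m$, Poisson summation gives $g_A(u)\ll(1+A/m^2)^{-5}$. In both cases
\[
\|g_A\|_2\ll m^{-1/2}\min(A,m)(1+A/m^2)^{-5}.
\]
By Cauchy's inequality and Parseval's identity, the multiplicative convolution $g=g_A*g'_{A'}$ satisfies $\sum_\psi|\widehat g(\psi)|\le\|g_A\|_2\|g'_{A'}\|_2$. Integrating over $A$ proves \eqref{eq:flat}.

Now take $\alpha=\mu\chi\psi_0$ and $\eps<(1-\Theta)/3$. For $0<\Re s<1$ put
\[
\widetilde E(s,\psi)=\int_0^\infty\widehat E(X;\psi)X^{-s-1}dX.
\]
Applying $X\partial_X$ to $E$ amounts to replacing $w$ by $-x\cdot\nabla w$, so \eqref{eq:flat} also holds for these derivatives. Integrating by parts, we may therefore insert any power of $1/|s|$ into the bounds for $\widetilde E$ which follow from \eqref{eq:flat}. On $\Re s=\Theta+2\eps$ the series for $1/L(s,\chi\ol\psi)$ converges, with partial sums $O_m(|s|)$. Hence
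\begin{equation}\label{eq:mellin}
\sum_{d=1}^\infty\alpha(d)E(P/d;d^{-1}r)=\sum_\psi\frac{\psi(r)}{2\pi i}\int_{(\Theta+2\eps)}\frac{\widetilde E(s,\psi)P^s}{L(s,\chi\ol\psi)}\,ds.
\end{equation}

Let $\sigma_\psi$ be the least of the numbers $1/2+j\eps$, $j\ge0$, such that $L(s,\chi\ol\psi)\ne0$ for $\Re s>\sigma_\psi$ and $|\Im s|\le P^\eps+2$. The zero density theorem \cite[Theorem 12.1]{mon} implies that, for $1/2\le\sigma\le1$ and $t\ge2$, the $L$-functions modulo $m$ have in total $O((mt)^{3(1-\sigma)/(2-\sigma)+\eps})$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le t$. Since $3(1-\sigma)/(2-\sigma)\le3/2-\sigma$, there are $\ll m^{3/2-\sigma}P^{O(\eps)}$ characters with $\sigma_\psi=\sigma$.

Move the part $|\Im s|\le P^\eps$ of each contour to $\Re s=\sigma_\psi+\eps$. Littlewood's argument \cite[Theorem 14.2]{tit} gives $1/L(s,\chi\ol\psi)\ll(m|s|)^\eps$ on the new contour. By the decay of $\widetilde E$, the parts with $|\Im s|\ge P^\eps$ contribute $O(1)$. It remains to estimate, for each $\sigma\le\Theta+\eps$,
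\[
P^{O(\eps)}\int_0^\infty\Big(\frac PX\Big)^{\sigma+\eps}\sum_{\sigma_\psi=\sigma}|\widehat E(X;\psi)|\,\frac{dX}X.
\]
By \eqref{eq:flat}, the contribution of $E^\flat$ is dominated by $X\asymp m^2$ and is $\ll P^{O(\eps)}mT^\sigma$. For $E^\sharp$, Cauchy's inequality bounds the inner sum by $P^{O(\eps)}m^{(1/2-\sigma)/2}\|E^\sharp\|_2$. The integral is then dominated by $X\asymp m^{3/2}$, and it is
\[
\ll P^{O(\eps)}m^{(1/2-\sigma)/2}\cdot P^\sigma m^{3(1/2-\sigma)/2}=P^{O(\eps)}mT^\sigma.
\]
So \eqref{eq:mellin} is $O(P^\eps mT^\Theta)$, after renaming $\eps$.

Adding the contributions of $\MM$ and of the exceptional zeros, we obtain
\[
N_{\det,w}(P;m,rk)=C_1P^2\log P+C_2P^2+C_3P\log P+C_4P+O(P^\eps mT^\Theta)
\]
for some $C_3$ and $C_4$ independent of $P$. To see that these vanish, fix $m$ and use $R^\all$ in place of $R$ in \eqref{eq:mob}. By Section \ref{sec:S}, the main term of $R^\all$ has no linear part. Its remainder is $O_m(\min(X,1/X))$, as are the derivatives of the remainder under $X\partial_X$. The analogue of \eqref{eq:mellin} then gives $C_1P^2\log P+C_2P^2+O_m(P^{\Theta+2\eps})$. Hence $C_3=C_4=0$.
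\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:beyond}]
We prove both bounds for standard problems and all $P\gg1$, with $(mP)^\eps$ in place of $P^\eps$ and with an extra term $1$ inside the first bracket. This suffices by Lemma \ref{lem:red}. Indeed, there are $O(P^\eps)$ values $e\ll P$, the main terms for larger $e$ add up to $O(P^\eps)$, and $P^{2/3}m^{-1/2}\ge1$ when $m\le P$.

We must estimate the sum over $d$ of $\alpha(d)(R^\all(X;d^{-1}r)-c_2X^2)$, where $X=P/d$. The terms with $d\gg P$ contribute $O(P^{1+\eps}m^{-3+\eps})$, which is acceptable. Among the others we first remove three kinds of terms.
\begin{itemize}
\item For $X\ge m^{3/2}$, the terms $E_q$ of Lemma \ref{lem:large}. They are $O(m^\eps YH^{-1/2})$, because $H\le qJ_q$.
\item For $X<m^{3/2}$, the term $c_2X^2$. It satisfies the same bound, because $H\ll m$.
\item For $X<m^{3/2}$, the exceptional zeros. They are multiples of a primitive zero in $\Z k+mV$, which has size at least $H$. Their total contribution is $O(P^\eps(P/(mH)+1))$.
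\end{itemize}
All of these are acceptable after summing over $d$. What remains is the sum of $\alpha(d)E'(X;d^{-1}r)$, where $E'=E^\circ$ for $X\ge m^{3/2}$ and $E'=R$ otherwise. By Lemmas \ref{lem:small} and \ref{lem:large},
\begin{equation}\label{eq:var}
\starsum r\sup_{X'\asymp X}|E'(X';r)|^2\ll m^\eps Y^2\Big(1+\frac{\min(Y,m/Y)}H\Big).
\end{equation}
The right side is $O(m^{1+\eps}Y^2/H)$, so the mean square bound follows from Minkowski's inequality.

For the pointwise bound, consider a dyadic range $d\asymp D$, with $DY=P/m$. If $Y>P^{1/3}$ then $Y>m^{1/2}$, since $Y\le P/m$. By the pointwise bound for $E^\circ$, the range contributes $\ll(mP)^\eps Dm^{1/2}\le(mP)^\eps P^{2/3}m^{-1/2}$. If $Y\le P^{1/3}$, Cauchy's inequality and \eqref{eq:var} show that it contributes
\[
\ll(mP)^\eps\Big(D^{1/2}+\frac D{m^{1/2}}\Big)Y\Big(1+\frac{\min(Y,m/Y)}H\Big)^{1/2}\ll(mP)^\eps\Big(\frac{P^{2/3}}{m^{1/2}}+\frac{P^{1/2}}{H^{1/2}}+\frac P{mH^{1/2}}\Big).\qedhere
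\]
\end{proof}

\begin{rem}
Suppose that $H(m,\vk)\le h\le m$. Then for some $q|m$ the vector $\vk$ is congruent modulo $m/q$ to a unit multiple of a zero of size at most $h/q$. There are $O((h/q)^{2+\eps})$ such zeros, and each gives $O((m/q)q^3)$ classes $\vk$. So $H\le h$ for only $O(m^{1+\eps}h^2)$ of the $m^{3+o(1)}$ classes. This justifies the claim about almost all $\vk$ in the introduction.
\end{rem}

\section{Examples}\label{sec:ex}
\begin{ex}\label{ex:1}
We use the familiar fact that zeros close to a fixed rational zero are forced into its tangent plane; compare \cite[Appendix A]{hss1}. Let $F$ be arbitrary, and now let $B$ denote its bilinear form. Choose a primitive zero $\vc$, an integer zero $\vc'$ with $b=B(\vc,\vc')\ne0$, and an integer vector $\vz$ orthogonal to both with $F(\vz)\ne0$. Fix a prime $p\nmid bF(\vz)$. For a large prime $n$ put
\[
m=pn,\qquad\vk=b(\vc+n\vz)-n^2F(\vz)\vc'.
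\]
Then $F(\vk)=0$ and $(m,\vk)=1$. If $\vx$ solves \eqref{eq:problem}, then $-bB(\vx,\vc)=F(\vx-b\vc)$ is divisible by $n^2$. On the other hand $B(\vx,\vc)\equiv-n^2bF(\vz)\not\equiv0\md p$. Hence $|\vx|\gg m^2$. The same holds for unit multiples of $\vk$, so we may replace $\vk$ by its primitive part. This shows that Corollary \ref{thm:cor} is sharp, and that no asymptotic formula can hold for all classes when $P=o(m^2)$.

Now take $w$ positive on a small sphere about the origin and supported close to it. Then $N_{F,w}(P;m,\vk)=0$ for $P\le2m^2$. If $\det F$ is not a square, Theorem \ref{thm:main2} gives $C_2\ge C^\prim\gg m^{-3}$. If $\det F$ is a square, Propositions \ref{prop:poisson} and \ref{prop:main} give $C_1\gg m^{-3}$. In either case the error is $\gg P/m\asymp P/\phi(m)$ for at least one of $P=m^2$ and $P=2m^2$.
\end{ex}

\begin{ex}\label{ex:2}
Let $m=1$ and $F(\vx)=x_1^2+x_2^2-x_3x_4$, which is the form in the second example of \cite{lin}. Take $w(\vx)=g(x_3+x_4)$ on the real zeros of $F$, where $g\ge0$ is smooth and supported in a short interval about $1$. Let $\widetilde g$ be the Mellin transform of $g$, and let $\chi_4$ be the non-principal character modulo $4$. Lemma \ref{lem:param} with $K=\Q(i)$ and Jacobi's four-square theorem give, for $\Re s>2$,
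\[
\int_0^\infty N_{F,w}(P;1,\vk)\frac{dP}{P^{s+1}}=\widetilde g(s)\,\frac{2(1-4^{1-s})\zeta(s)\zeta(s-1)}{L(s,\chi_4)}.
\]
The right side has a pole at the first zero $\frac12+(6.02\ldots)i$ of $L(s,\chi_4)$. So the error in Theorem \ref{thm:zeros} is not $o(P^{1/2})$.

For $F(\vx)=x_1x_4-x_2x_3$ and $w(\vx)=g\big((x_1^2+\dots+x_4^2)^{1/2}\big)$, the corresponding transform is
\[
8\,\widetilde g(s)\,\zeta(s/2)^2L(s/2,\chi_4)^2/\zeta(s).
\]
It has a pole at the first zero of $\zeta(s)$, so the same conclusion holds for square determinant.
\end{ex}

\end{document}
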